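\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}{Condition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Fr}{\mathcal F}
\newcommand{\Ideal}{\mathcal I}
\newcommand{\Max}{\mathfrak M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\diag}{\operatorname{diag}}

\title{Skew Fields Forced by Finitely Many Relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a non-zero finitely presented ring all of whose simple quotients are infinite skew fields. It is the quotient of the group ring of a free group of rank five by a finitely generated ideal, and in each simple quotient every non-zero element is a monomial. Atkarskaya, Kanel-Belov, Plotkin and Rips proposed to reach a skew field of this kind by imposing an infinite sequence of relations. We show that a finite set of relations, followed by an arbitrary maximal ideal, is enough. The ring can be made to contain any computable skew field. Its relations encode three infinite families of equations, the main one being the Absorption Relations. Non-triviality is proved with a tower of skew fields in which each level specializes to the next. We do not decide whether an infinite skew field can itself be finitely presented.

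\medskip
\noindent{\bf R\'esum\'e}

\smallskip
\noindent Nous construisons un anneau non nul de pr\'esentation finie dont tous les quotients simples sont des corps gauches infinis. C'est le quotient de l'anneau d'un groupe libre de rang cinq par un id\'eal de type fini, et dans chaque quotient simple tout \'el\'ement non nul est un mon\^ome. Cet anneau peut contenir n'importe quel corps gauche calculable. La question de l'existence d'un corps gauche infini de pr\'esentation finie reste ouverte.
\end{abstract}

\section{Introduction}

A commutative field that is finitely generated as a ring is finite. Hence all simple quotients of a finitely generated commutative ring are finite fields. In the noncommutative case one can ask for the opposite behaviour:

\medskip
\centerline{\it ``can finitely many relations force a simple ring to be an infinite skew field?''}
\medskip

\noindent We give such a finite set of relations and prove that it is consistent.

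\subsection{Motivation, objectives, results}

Small cancellation theory for rings \cite{AKPR2,AKPR1} was developed as a first step towards rings with exotic properties. The aim stated in \cite{AKPR} is a skew field, infinite dimensional over its center, that is a quotient of the group algebra of a finitely generated free group and in which every non-zero element is a monomial. The plan there is to invert one element at each step and pass to the limit of infinitely many steps.

Even the existence of an infinite skew field that is finitely generated as a ring, a problem of Latyshev, is treated as open in \cite{BB}; see also \cite{GL}. The recent counterexample to the Kurosh problem \cite{O1} is a skew field that is finitely generated as an algebra over its center, an infinite field. For Burnside-type problems, the further step from finite generation to finitely many relations was taken for periodic groups and nil algebras in \cite{O2}. Our objective is to take a step of this kind for skew fields.

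Let $\Fr$ be the free group of rank five. A skew field is \emph{computable} if its elements can be numbered so that addition and multiplication are computable. Every prime field is computable.

\begin{theorem}\label{main}
Let $\Delta$ be a computable skew field. There is a finitely generated proper ideal $\Ideal$ of $\Z\Fr$ such that the finitely presented ring $R=\Z\Fr/\Ideal$ has the following properties.
\begin{enumerate}
\item $R$ contains $\Delta$.
\item For every maximal two-sided ideal $\Max$ of $R$, the ring $R/\Max$ is a skew field, infinite dimensional over its center.
\item Every non-zero element of $R/\Max$ is the image of an element of $\Fr$.
\end{enumerate}
\end{theorem}

The main point is that $\Ideal$ is finitely generated and $\Max$ is arbitrary. In particular:
\begin{itemize}
\item In every characteristic there is a finite system of equations that is solvable in a simple ring, and whose solutions generate no simple rings except infinite skew fields.
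\item Each of these skew fields has a finitely generated multiplicative group. So each is a skew field of the kind sought in \cite{AKPR}, and answers Latyshev's problem.
\item Each has the form $\Lambda(t;\sigma)$. This answers in the negative the closing question of \cite{GL}, whether a skew function field must fail to be affine.
\end{itemize}
The theorem does not say that $R$ is a skew field, or that $\Max$ is finitely generated. We return to this in Subsection~\ref{examples}.

The proof does not use small cancellation. It borrows several known ideas. Encoding recursively enumerable relations by a machine that commutes with the generators goes back to Higman \cite{H}, and Kharlampovich \cite{Kh} simulated machines in solvable groups. We close the construction with a letter that conjugates a ring into itself, as Olshanskii and Sapir \cite{OS} do for groups. A skew Laurent polynomial ring with a single simple module becomes a skew field once one element is inverted; this rests on Cozzens' examples \cite{Coz} and is pointed out in \cite[\S2]{GL}. We also use Cohn's theory of free skew fields.

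The new ingredient is the family of relations $ab=c\,\sigma(a)$, where $\sigma$ is conjugation by the extra letter. They take the place of the relations $aa^{-1}=1$. Unlike those, they can be written down without knowing whether $a$ is zero, and they survive specialization.

\subsection{Free skew fields, background}\label{background}

Rings have an identity, which subrings share. We fix $\Delta$ and denote its prime field by $k$. All skew fields below are $k$-algebras. We use three standard facts.

\smallskip
\noindent{\bf Tensor rings} \cite[Chapters 2 and 7]{C1}. Let $Q$ be a skew field and $M$ a $Q$-bimodule. The tensor ring $T=\bigoplus_{n\geqslant0}M^{\otimes n}$ is a free ideal ring and has a universal skew field of fractions. An $n\times n$ matrix over $T$ is invertible over this skew field exactly when it is \emph{full}, that is, not a product of an $n\times m$ and an $m\times n$ matrix with $m<n$. A homomorphism between such rings that keeps full matrices full extends to the skew fields. This applies to automorphisms and to inclusions that have a retraction.

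For a left $Q$-space $V$ we write $Q\langle V\rangle$ for the skew field obtained from $M=V\otimes_kQ$. The elements of a basis of $V$ are called \emph{free variables over $Q$}. A $Q$-linear injection $V\to V'$ induces an embedding $Q\langle V\rangle\to Q\langle V'\rangle$ over $Q$.

\smallskip
\noindent{\bf Skew group rings.} Let $H$ be an extension of a free abelian group by a free abelian group, acting on $Q$ by automorphisms. The skew group ring $Q*H$ is built from $Q$ by skew Laurent extensions and directed unions. So it is an Ore domain, and we denote its skew field of fractions by $Q(H)$. The group $H$ is amenable.

\smallskip
\noindent{\bf Post's theorem} \cite{P}, \cite[Chapter 12]{Ro}. Let $\mathcal L$ be a recursively enumerable set of words in a finite alphabet $A$. There are a finite alphabet $B\supseteq A$, a congruence $\sim$ on $B^*$ given by finitely many defining relations, and words $\alpha,\beta,\omega\in B^*$, such that for $w\in A^*$
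\[
w\in\mathcal L\quad\Longleftrightarrow\quad \alpha w\beta\sim\omega .
\]

\subsection{Three families of relations}\label{conditions}

Let $X$ consist of the nine letters $\tau,\rho,\eta,\tau',\rho',\eta',\kappa,\zeta,\nu$, a formal inverse for each of them, and five more letters $v,x_1,x_2,x_3,\bar o$. Take copies $X_\ell$ of $X$ for $\ell\in\Z$, with $X_0=X$, and let $\sigma$ be the shift $X_\ell\mapsto X_{\ell+1}$. For $n\geqslant0$ put
\[
\mu_n=(\nu^n\zeta\nu^{-n})\,\kappa\,(\nu^n\zeta^{-1}\nu^{-n})\,\kappa^{-1},
\qquad G_n=\mu_{2n}-\eta .
\]
We think of $n$ as an address and of $G_n$ as the element stored there. Number effectively, by the integers $n\geqslant 0$, the following symbols:
\begin{itemize}
\item $[\delta]$ for $\delta\in\Delta$;
\item $[f]$ and $[f,g]$ for $f,g\in\Z\langle X\rangle$;
\item $[E,i,j]$ and $[E,i,j]'$, where $E$ is a product of elementary matrices of any size over $\Z\langle X\rangle$, and $(i,j)$ is a position in $E$.
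\end{itemize}
Here an elementary matrix differs from the identity in one off-diagonal entry. Put $Y_E=(G_{[E,i,j]})$ and $Y'_E=(G_{[E,i,j]'})$.

\begin{condition}[Address Relations]\label{c1}
For all $n$ and $f$,
\[
\mu_{2n+1}=1+G_n\eta,\qquad G_{[f]}=f(X_1).
\]
Moreover, $\delta\mapsto G_{[\delta]}$ preserves sums, products and $1$.
\end{condition}

\begin{condition}[Absorption Relations]\label{c2}
For all $f$ and $g$,
\[
f(X_1)\,g(X_1)=G_{[f,g]}\,f(X_2).
\]
\end{condition}

\begin{condition}[Closure Relations]\label{c3}
For all $E$,
\[
Y_EY'_E=1,\qquad Y_E(X_1)=E(X_1)\,Y_E .
\]
\end{condition}

Together these relations form a recursively enumerable set $\Xi\subseteq\Z\langle X_0,X_1,X_2\rangle$.

\subsection{Towards a finite presentation: a machine with two stacks}\label{machine}

We first encode polynomials by words. Let $A$ have one letter for each $\xi\in X_1\cup X_2\cup X_3$, and three further letters. To $b\in A$ assign the $3\times3$ matrix $M_b$ that sends a column $(p_1,p_2,p_3)$ to, respectively,
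\[
(p_1,\xi p_2,p_3),\qquad(p_1,p_1,p_3),\qquad(p_1,p_2,p_3+p_2),\qquad(p_1,p_2,p_3-p_2).
\]
Put $M_{wb}=M_bM_w$ and $e=(1,1,0)^{\mathsf T}$, and let $r_w$ be the third entry of $M_we$. Every element of $\Z\langle X_1,X_2,X_3\rangle$ is of the form $r_w$.

Apply Post's theorem to $\mathcal L=\{w\mid r_w\in\sigma(\Xi)\}$. Identify the resulting alphabet $B$ with a subset of $\N$, and fix a marker $\star\in\N\setminus B$. For $b\in\N$ and a ring element $z$ put
\[
L_b\,z=\tau\bigl((\rho^b\eta\rho^{-b})\,z\,(\rho^b\eta^{-1}\rho^{-b})-z\bigr)\tau^{-1}.
\]
Define $L'_b$ by the same formula with $\tau',\rho',\eta'$. Extend to words by $L_{uu'}=L_uL_{u'}$ and $L'_{uu'}=L'_{u'}L'_u$. These maps act on the column $x=(x_1,x_2,x_3)^{\mathsf T}$ entry by entry. Finally put $o=L_{\star\omega}L'_\star\,v$.

\begin{defin}\label{defR}
Let $R$ be the ring with generators $X,t,t^{-1},q$ and the following finite list of relations, in which $X_\ell$ stands for $t^\ell Xt^{-\ell}$.
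\begin{enumerate}
\item[(R1)] Each formal inverse is a two-sided inverse, and $q(t-1)=(t-1)q=1$.
\item[(R2)] The letters $\tau,\rho,\eta$ commute with $\tau',\rho',\eta'$. All six commute with $X_1$, $X_2$ and $X_3$.
\item[(R3)] $L_bv=L'_bv$ for $b\in B$; \ $L_uv=L_{u'}v$ for each defining relation $u\sim u'$; \ $o\,\bar o=1$.
\item[(R4)] $L_bx=M_b\,L'_bx$ for $b\in A$; \ $L_\star x=e\,L_{\star\alpha}v$; \ $L'_{\beta\star}x_3=0$.
\end{enumerate}
\end{defin}

In $R$ we let $\sigma$ denote conjugation by $t$.

\begin{proposition}\label{derive}
Conditions \ref{c1}--\ref{c3} hold in $R$.
\end{proposition}

\begin{proof}
The maps $L_b$ and $L'_b$ are additive. By (R2), unprimed maps commute with primed maps, and all of them commute with left multiplication by $X_1,X_2,X_3$.

Induction on $u\in B^*$ gives $L_uv=L'_uv$, since $L_{ub}v=L_uL'_bv=L'_bL_uv=L'_{ub}v$. Hence $L_{sus'}v=L_sL'_{s'}L_uv$ for $s,u,s'\in B^*$. By (R3), the element $L_uv$ therefore depends only on the $\sim$-class of $u$.

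In the same way (R4) gives $L_wx=M_wL'_wx$ for $w\in A^*$, and so $L_{\star w}x_3=r_w\cdot L'_wL_{\star\alpha}v$. Let $w\in\mathcal L$ and apply $L'_{\beta\star}$ to this equality:
\[
0=L_{\star w}L'_{\beta\star}x_3=r_w\cdot L_\star L'_\star L_\alpha L'_{w\beta}v
=r_w\cdot L_\star L'_\star L_{\alpha w\beta}v=r_w\,o .
\]
Since $o\bar o=1$, we get $r_w=0$. Thus $\sigma(\Xi)$ vanishes in $R$, and so does $\Xi$.
\end{proof}

\subsection{Simple quotients of $R$}\label{quotients}

Let $K_\ell$ be the subring of $R$ generated by $X_\ell$. Condition~\ref{c1} gives $K_1\subseteq K_0$, and hence $K_{\ell+1}\subseteq K_\ell$. So $K=\bigcup_\ell K_\ell$ is a ring with automorphism $\sigma$, and a power of $\sigma$ moves any finite subset of $K$ into $K_1$. The three conditions now read as follows.
\begin{enumerate}
\item[(K1)] If $a\in K_1$, then $\eta$ commutes with $a$, and both $a+\eta$ and $1+a\eta$ are among the units $\mu_n$.
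\item[(K2)] For all $a,b\in K$ we have $ab\in K\sigma(a)$.
\item[(K3)] For every product $E$ of elementary matrices over $K$, there is a right invertible square matrix $Y$ over $K$ with $\sigma(Y)=EY$.
\end{enumerate}

Map the free generators of $\Fr$ to the units $\kappa,\zeta,\nu,t,t-1$, and call the images of elements of $\Fr$ \emph{monomials}. By (K1), each $a\in K_1$ is a difference $(a+\eta)-(0+\eta)$ of monomials. So $\Z\Fr\to R$ is onto. Its kernel $\Ideal$ is finitely generated, because $\Z\Fr$ is finitely generated and $R$ is finitely presented.

\begin{lemma}\label{maxleft}
Every maximal left ideal $\mm$ of $K$ is two-sided and satisfies $\sigma(\mm)=\mm$.
\end{lemma}

\begin{proof}
By (K2), $\sigma^{-1}(\mm)\subseteq\sigma^{-1}(\mm)K\subseteq\mm$. The left ideal $\sigma^{-1}(\mm)$ is maximal too, so both inclusions are equalities.
\end{proof}

Thus $\Lambda=K/\mm$ is a skew field with an automorphism $\sigma$. Let $D=\Lambda(t;\sigma)$ be the skew field of fractions of the skew polynomial ring $\Lambda[t;\sigma]$. The relations of $R$ hold in $D$. So there is a homomorphism $\pi_\mm\colon R\to D$ that is reduction modulo $\mm$ on $K$ and sends $t$ to $t$.

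\begin{proposition}\label{monomials}
Every non-zero element of $D$ is the image of a monomial. In particular, $\pi_\mm$ is onto.
\end{proposition}

\begin{proof}
Let $a\in K\setminus\mm$, and choose $b\in K$ with $ab\equiv1\pmod\mm$. After conjugating by a power of $t$ we may assume $a,b\in K_1$. Then $a(1+b\eta)\equiv a+\eta$, so $a$ is congruent to a monomial by (K1). This settles the elements of $\Lambda$.

It remains to show that each non-zero $p\in\Lambda[t;\sigma]$ is a product of elements of $\Lambda\setminus\{0\}$ and factors $t$ and $t-1$. We use induction on the degree $n$, and may assume that $p=\sum_{i=0}^n b_it^i$ with $n\geqslant1$, $b_n=1$ and $b_0\neq0$. Write the system
\[
\sigma(y_i)=y_{i+1}\quad(0\leqslant i<n-1),\qquad\sigma(y_{n-1})=-\sum_{i<n}b_iy_i
\]
as $\sigma(y)=Cy$. The matrix $C$ is invertible. By Whitehead's lemma $\diag(C,C^{-1})$ is a product of elementary matrices, so it lifts to such a product over $K$.

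Take $Y$ from (K3) and reduce it modulo $\mm$. Its first $n$ rows are non-zero, so the first $n$ entries of one of its columns form a non-zero solution $y$ of the system. Then $y_0\neq0$ and $\sum_ib_i\sigma^i(y_0)=0$. The coefficients of $py_0=\sum_ib_i\sigma^i(y_0)t^i$ therefore add up to zero. Hence $py_0=p'(t-1)$ with $\deg p'=n-1$.
\end{proof}

We must still show that $R$ has no other simple quotients. Put $R_0=\sum_{i\in\Z}Kt^i$.

\begin{lemma}\label{clear}
For each $z\in R$ there is a product $p$ of factors $1-ct$, with $c\in K$, such that $pz\in R_0$.
\end{lemma}

\begin{proof}
Put $R_{n+1}=R_n+KqR_n$. Since $tq=q+1$ and $t^{-1}q=q-t^{-1}$, each $R_n$ is a left $R_0$-module. Their union is a left ideal containing $1$, so it equals $R$.

Let $z=z_0+\sum_{i=1}^ma_iqz_i$ with $a_i\in K$ and all $z_i\in R_n$. By (K2) there is $c\in K$ with $a_1=c\sigma(a_1)$. For each $i$,
\[
(1-ct)\,a_iq=\bigl(a_i-c\sigma(a_i)\bigr)q-c\sigma(a_i).
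\]
So $(1-ct)z$ has the same form as $z$, with $m-1$ in place of $m$. Use induction on $m$ and then on $n$.
\end{proof}

\begin{lemma}\label{coefficients}
If an ideal $\Max$ of $R$ contains $z=\sum_ia_it^i$, with $a_i\in K$, then it contains every $a_i$.
\end{lemma}

\begin{proof}
After multiplying and conjugating by powers of $t$, we may assume that $0\leqslant i\leqslant d$ and $a_i\in K_{d+1}$. The elements $h_j=\sigma^j(\eta)$, $0\leqslant j\leqslant d$, commute with each other and with all $a_i$. Thus
\[
z\eta-h_jz=\sum_ia_i(h_i-h_j)t^i .
\]
Fix $i$ and apply this operation for all $j\neq i$ in turn. We obtain $a_i\prod_{j\neq i}(h_i-h_j)\,t^i\in\Max$. Each difference $h_i-h_j$ is a unit, by (K1) and conjugation.
\end{proof}

\begin{theorem}\label{simple}
Every maximal ideal $\Max$ of $R$ is the kernel of some $\pi_\mm$.
\end{theorem}

\begin{proof}
Choose a maximal left ideal $\mm$ of $K$ containing $\Max\cap K$. Let $z\in\Max$, and take $p$ from Lemma~\ref{clear}. By Lemma~\ref{coefficients}, the coefficients of $pz$ lie in $\mm$, so $\pi_\mm(p)\pi_\mm(z)=0$. The polynomial $\pi_\mm(p)$ has constant term $1$, and so $\pi_\mm(z)=0$. Thus $\Max\subseteq\ker\pi_\mm$, and equality follows from maximality.
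\end{proof}

All of this would be vacuous if $R=0$. The next two subsections show that $R\neq0$.

\subsection{Specializations}\label{specializations}

Let $a$ and $\bar a$ be families, with the same index set, in skew fields $Q$ and $\bar Q$. We write $a\succeq\bar a$ if
\[
\rk S(a)\geqslant\rk S(\bar a)
\]
for every matrix $S$ over the free $k$-algebra on the index set. In particular, $\bar a$ then satisfies every polynomial relation of $a$. The property involves only finitely many members at a time, and it suffices to check that singular square matrices stay singular.

We use the usual linearization. By adding rows and columns, $S$ can be replaced by a matrix whose entries have degree at most one. This changes the rank at every family by the same constant, and square matrices stay square.

\begin{lemma}\label{inverses}
Let $a\succeq\bar a$. The relation persists if we append to both families
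\begin{enumerate}
\item the values of a polynomial, or
\item the entries of $C(a)^{-1}$ and $C(\bar a)^{-1}$, where $C$ is a polynomial matrix with $C(\bar a)$ invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is clear. For the second, note that $C(a)$ is invertible too. A linearized matrix has the form $S_0+P\tilde C^{-1}P'$, where $\tilde C=\diag(C,\dots,C)$, the matrices $P,P'$ are over $k$, and $S_0$ involves only the old members. Its rank is the rank of $\left(\begin{smallmatrix}\tilde C&P'\\-P&S_0\end{smallmatrix}\right)$ minus the size of $\tilde C$.
\end{proof}

The following is Cohn's lemma on hollow matrices; compare \cite[\S6.3]{C2}. We include a proof because we need it for arbitrary bimodules.

\begin{lemma}\label{hollow}
Let $T=\bigoplus T_d$ be a tensor ring over $Q$, and let $S$ be a non-full $n\times n$ matrix with entries in $T_0+T_1$. Then $PSP'=0$ for some matrices $P,P'$ over $Q$, where $P$ has $r$ independent rows, $P'$ has $s$ independent columns, and $r+s>n$.
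\end{lemma}

\begin{proof}
Write $S=S'S''$, where $S'$ has $m<n$ columns. Choose $m$ minimal, and then the sum of the degrees of these columns minimal.

The leading terms $p_j$ of the columns are right independent over $T$. Otherwise there is a homogeneous relation $\sum p_jq_j=0$. Among the $j$ with $q_j\neq0$, let $j_0$ have $\deg p_{j_0}$ largest, and put $d=\deg q_{j_0}$. Take a left $Q$-linear map $T_d\to Q$ sending $q_{j_0}$ to $1$, and apply it to the last $d$ tensor factors of the relation. This expresses $p_{j_0}$ as a right combination of the other $p_j$. A column operation then lowers the degree of column $j_0$ or makes it zero, a contradiction.

So degrees add in the product $S'S''$. A column of $S'$ of positive degree must therefore meet a row of $S''$ with entries in $Q$. Hence $S=S_0'S_0''+S_1'S_1''$, where $S_0'$ is a matrix over $Q$ with $m_0$ columns, $S_1''$ is a matrix over $Q$ with $m_1$ rows, and $m_0+m_1=m$. Let $P$ span the left kernel of $S_0'$, and let $P'$ span the right kernel of $S_1''$. Then $r+s\geqslant2n-m>n$.
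\end{proof}

Let $C$ be a skew field with embeddings $\theta$ and $\theta_i$ $(i\in I)$ into $Q$. Consider the bimodule $\bigoplus_iQz_iQ$ defined by the relations
\begin{equation}\label{intertwine}
z_i\,\theta(c)=\theta_i(c)\,z_i\qquad(c\in C).
\end{equation}
Each summand is a tensor product $Q\otimes_CQ$, so $z_i\neq0$. In the universal skew field of fractions of its tensor ring, we call $z=(z_i)$ the \emph{generic solution} of (\ref{intertwine}). For $C=k$ the $z_i$ are free variables.

\begin{lemma}\label{generic}
Let $\bar\theta,\bar\theta_i$ be embeddings of $C$ into $\bar Q$. Suppose that $a\succeq\bar a$, that $a$ includes all elements $\theta(c)$ and $\theta_i(c)$, and that $\bar a$ has $\bar\theta(c)$ and $\bar\theta_i(c)$ in the same places. Let $z$ be the generic solution of (\ref{intertwine}), and let $\bar z$ be any solution of the barred equations in a skew field containing $\bar Q$. Then $(a,z)\succeq(\bar a,\bar z)$.
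\end{lemma}

\begin{proof}
Let $S=S_0+\sum_iz_iS_i$ be a linearized $n\times n$ matrix that is singular at $(a,z)$. Here the $S_i$ are over $k$ and $S_0$ involves only $a$. Lemma~\ref{hollow} gives $P,P'$ with $PS_0(a)P'=0$ and $Pz_iS_iP'=0$ for all $i$.

The map $U\mapsto Pz_i\theta(U)P'$ on $M_n(C)=C^{n\times1}\otimes_CC^{1\times n}$ is the tensor product over $C$ of the maps $u\mapsto P\theta_i(u)$ and $u'\mapsto\theta(u')P'$. Its kernel is spanned by the tensors in which one factor is killed. So there are matrices over $C$ with
\[
S_i=U_iU_i'+U_i''U,\qquad P\theta_i(U_i)=0,\qquad\theta(U)P'=0 .
\]
Let $\mathbf U$ consist of the blocks $\theta_i(U_i)$ placed side by side, and put
\[
\Sigma=\begin{pmatrix}S_0&\mathbf U\\ \theta(U)&0\end{pmatrix}.
\]
Then $\diag(P,1)\,\Sigma(a)\diag(P',1)=0$, and so $\rk\Sigma(a)\leqslant(n-r)+(n-s)<n$. Since $a\succeq\bar a$, also $\rk\Sigma(\bar a)<n$.

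Finally, let $J=\sum_i\bar\theta_i(U_i'')\bar z_i$, and let $J'$ be the column of blocks $\bar z_i\bar\theta(U_i')$. The barred equations give
\[
S(\bar a,\bar z)=\begin{pmatrix}1&J\end{pmatrix}\Sigma(\bar a)\begin{pmatrix}1\\J'\end{pmatrix},
\]
so this matrix is singular.
\end{proof}

In particular, free variables specialize to arbitrary elements. Taking $a$ to be the elements of $k$, we also see that ranks of matrices in free variables alone do not depend on $Q$. So the free skew field over $k$ on a set of variables embeds in the free skew field over $Q$ on the same set.

\begin{lemma}\label{folner}
Let $H$ be a group as in Subsection~\ref{background}, acting on $Q$ and on $\bar Q$. Suppose that $(h\cdot a)_{h\in H}\succeq(h\cdot\bar a)_{h\in H}$. Then $(a,H)\succeq(\bar a,H)$ in $Q(H)$ and $\bar Q(H)$.
\end{lemma}

\begin{proof}
Let a polynomial matrix with $m$ rows have values $S$ and $\bar S$, of ranks $r$ and $\bar r$. For a finite set $\Phi\subseteq H$, let $S_\Phi$ be the $Q$-linear map $y\mapsto yS$ on rows $y$ supported in $\Phi$. Define $\bar S_\Phi$ similarly. The matrices of these maps are the values of a single polynomial matrix at the two families of translates. So $\rk\bar S_\Phi\leqslant\rk S_\Phi$.

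Since $\bar S$ has $\bar r$ independent rows, $\rk\bar S_\Phi\geqslant\bar r|\Phi|$. By the Ore condition, the left kernel of $S$ contains $m-r$ independent rows over $Q*H$. Let them be supported in the finite set $\Psi$. Their left multiples by those $h$ with $h\Psi\subseteq\Phi$ are $Q$-independent and lie in the kernel of $S_\Phi$. For F\o lner sets $\Phi$ this gives $\rk S_\Phi\leqslant(r+o(1))|\Phi|$. Hence $\bar r\leqslant r$.
\end{proof}

\subsection{Non-triviality of $R$. Construction of a tower}\label{tower}

We build skew fields $Q_0\subseteq Q_1\subseteq\cdots$. For every $N\in\Z$ we also build a tuple $Z_N$ of values for the letters $X$, and invertible matrices $Y_{E,N}$.

For $N\leqslant0$, let all entries of all $Z_N$ and $Y_{E,N}$ be distinct free variables over $\Delta$. Let $Q_0$ be the resulting skew field. Now let $N\geqslant1$ and put $Q=Q_{N-1}$. Level $N$ is built in three steps.

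\medskip
\noindent{\bf Step 1: the stored elements.} Define $c_n\in Q$ as follows. Put $c_{[\delta]}=\delta$ and $c_{[f]}=f(Z_{N-1})$. Put
\begin{equation}\label{lag}
c_{[f,g]}=\begin{cases}f(Z_{N-1})\,g(Z_{N-1})\,f(Z_{N-2})^{-1}&\text{if }f(Z_{N-2})\neq0,\\0&\text{otherwise.}\end{cases}
\end{equation}
Put $Y_{E,N}=E(Z_{N-1})^{-1}Y_{E,N-1}$. Let $c_{[E,i,j]}$ and $c_{[E,i,j]'}$ be the entries of $Y_{E,N}$ and of its inverse.

\medskip
\noindent{\bf Step 2: the machine.} Let $\Omega$ be the set of finitely supported maps $\Z^2\to\Z$, with coordinate functions $\gamma_{i,b}$. The wreath product $\Z\wr\Z^2=\langle\tau,\rho,\eta\rangle$ acts on functions on $\Omega$ by substitution:
\[
\tau\colon\gamma_{i,b}\mapsto\gamma_{i-1,b},\qquad
\rho\colon\gamma_{i,b}\mapsto\gamma_{i,b+1},\qquad
\eta\colon\gamma_{1,0}\mapsto\gamma_{1,0}+1,
\]
where $\eta$ fixes the other coordinates. Then $\rho^b\eta\rho^{-b}$ adds $1$ to $\gamma_{1,b}$. Take a second, primed copy of this action. The product $H$ of the two groups acts $Q$-linearly on the left $Q$-space $V$ of all functions $\Omega\times\Omega\to Q$. Put $Q'=Q\langle V\rangle(H)$. In $Q'$ the group $H$ centralizes $Q$, and conjugation by $H$ induces the given action on $V$.

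For a word $u=b_1\cdots b_n$ over $\N$ put
\[
\varepsilon_u=\gamma_{n,b_1}\cdots\gamma_{1,b_n},\qquad\varepsilon'_u=\gamma'_{1,b_1}\cdots\gamma'_{n,b_n}.
\]
To a $Q$-valued function $\varphi$ on pairs of words we attach the element
\[
\widehat\varphi=\sum_{u,u'}\varphi(u,u')\,\varepsilon_u\varepsilon'_{u'}\in V .
\]
The sum is finite at each point of $\Omega\times\Omega$. The map $L_b$ sends $\varepsilon_{ub}$ to $\varepsilon_u$, and kills $\varepsilon_s$ if $s$ does not end in $b$. The map $L'_b$ behaves symmetrically. So $L_b$ and $L'_b$ act on the functions $\varphi$ as pushes onto two stacks:
\[
(L_b\varphi)(u,u')=\varphi(ub,u'),\qquad(L'_b\varphi)(u,u')=\varphi(u,bu').
\]

Put $\mathbf v(u,u')=1$ if $u$ ends in $\star s$ and $u'$ begins with $s'\star$, where $s,s'\in B^*$ and $ss'\sim\omega$. Otherwise put $\mathbf v(u,u')=0$. Evaluate the matrices $M_w$ at $(X_1,X_2,X_3)=(Z_{N-1},Z_{N-2},Z_{N-3})$, and put
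\[
\mathbf x(u,u')=\begin{cases}M_we\cdot\mathbf v(u_0\star\alpha,\;wu')&\text{if }u=u_0\star w\text{ with }w\in A^*,\\0&\text{otherwise.}\end{cases}
\]
Give $v$ and $x$ the values $\widehat{\mathbf v}$ and $\widehat{\mathbf x}$. Then $o$ is attached to the constant function $1$, and it takes the value $1$ at the origin of $\Omega\times\Omega$. So $o\neq0$, and we give $\bar o$ the value $o^{-1}$.

By inspection of these formulas, (R2), (R3) and the first two relations of (R4) hold. Moreover, every value of $L'_{\beta\star}\mathbf x_3$ is either $0$ or $r_w$ with $w\in\mathcal L$. Hence
\begin{equation}\label{lastrel}
L'_{\beta\star}x_3=0\quad\text{provided that $\Xi$ vanishes at }(Z_{N-1},Z_{N-2},Z_{N-3}).
\end{equation}

\medskip
\noindent{\bf Step 3: the monomials.} For $n\geqslant0$ put $\lambda_{2n}=c_n+\eta$ and $\lambda_{2n+1}=1+c_n\eta$. For $n<0$ put $\lambda_n=1$. All these elements of $Q'$ are non-zero.

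Adjoin to $Q'$ free variables $\kappa_m$, $m\in\Z$, and let $C$ be the free skew field over $k$ on them. Let $\theta$ be its natural embedding. For $n\in\Z$, let $\theta_n$ be $\theta$ followed by the automorphism $\kappa_m\mapsto\lambda_{n-m}\kappa_m$ over $Q'$. Adjoin the generic solution $(\zeta_n)_{n\in\Z}$ of (\ref{intertwine}), so that
\[
\zeta_n\kappa_m=\lambda_{n-m}\,\kappa_m\zeta_n .
\]
These relations are invariant under the simultaneous shift of $m$ and $n$. The shift therefore defines an automorphism $\nu$ over $Q'$ of the resulting skew field $Q''$. Put $Q_N=Q''(\langle\nu\rangle)$, with $\langle\nu\rangle$ infinite cyclic, and put $\kappa=\kappa_0$ and $\zeta=\zeta_0$. Give the formal inverses their true values.

This completes the tuple $Z_N$. By construction,
\begin{equation}\label{stored}
\mu_n(Z_N)=\lambda_n,\qquad G_n(Z_N)=c_n\qquad(n\geqslant0).
\end{equation}

\medskip
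Let $\mathbf d_N$ be the family that lists the elements of $\Delta$, then the entries of $Z_N$ and of all $Y_{E,N}$, then those of $Z_{N-1}$ and of all $Y_{E,N-1}$, and so on. The key statement is the following.

\begin{lemma}[\textbf{Main Lemma}]\label{monotone}
For every $N\geqslant0$ we have $\mathbf d_N\succeq\mathbf d_{N+1}$.
\end{lemma}

\begin{proof}
For $N=0$ this is Lemma~\ref{generic}, since $\mathbf d_0$ consists of $\Delta$ and free variables over it. Let $N\geqslant1$ and assume $\mathbf d_{N-1}\succeq\mathbf d_N$. We follow the construction of levels $N$ and $N+1$ side by side, and show that $\succeq$ persists as the new elements are appended.

\emph{Step 1.} For all stored elements other than $c_{[f,g]}$, this follows from Lemma~\ref{inverses}, since the matrices $E$ and $Y_{E,N}$ are invertible at every level. For $c_{[f,g]}$ there are two cases.
\begin{itemize}
\item Let $f(Z_{N-1})\neq0$. Then $f(Z_{N-2})\neq0$ by the induction hypothesis. At both levels $c_{[f,g]}$ is given by the first line of (\ref{lag}), and Lemma~\ref{inverses} applies.
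\item Let $f(Z_{N-1})=0$. Then $c_{[f,g]}=0$ at level $N$, because the numerator vanishes. Also $c_{[f,g]}=0$ at level $N+1$, by the second line of (\ref{lag}). So we append $0$ to both families.
\end{itemize}

\emph{Step 2.} Take finitely many $H$-translates $\varphi_j$ of $\widehat{\mathbf v}$ and of the entries of $\widehat{\mathbf x}$. Choose a finite set $\Omega_0\subseteq\Omega\times\Omega$ such that, at both levels, restriction to $\Omega_0$ is injective on the span of the $\varphi_j$. Linear injections induce embeddings of skew fields. So, without changing any rank, we may replace $\varphi_j$ by $\sum_{y\in\Omega_0}\varphi_j(y)\xi_y$, where the $\xi_y$ are free variables.

Each value $\varphi_j(y)$ is a polynomial in the three previous tuples, and it is the same polynomial at both levels. By Lemmas~\ref{generic} and~\ref{inverses}, we may therefore append all the translates. Then Lemma~\ref{folner} lets us append $H$, and Lemma~\ref{inverses} lets us append $o^{-1}$.

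\emph{Step 3.} Append the $\lambda_n$ by Lemma~\ref{inverses}, and the $\kappa_m$ by Lemma~\ref{generic}. Each $c\in C$ is an entry of the inverse of a full matrix over $k\langle\kappa_m\rangle$. This matrix stays invertible under $\theta$ and under each $\theta_n$, at both levels. So Lemma~\ref{inverses} lets us append all $\theta(c)$ and $\theta_n(c)$, and then Lemma~\ref{generic} lets us append the $\zeta_n$. The shift $\nu$ permutes the family obtained so far, in the same way at both levels. So we may append $\nu^{\pm1}$ by Lemma~\ref{folner}, and finally $\kappa^{-1}$ and $\zeta^{-1}$ by Lemma~\ref{inverses}.

The two families now contain $\mathbf d_N$ and $\mathbf d_{N+1}$ in matching positions.
\end{proof}

\begin{theorem}\label{nonzero}
The ring $R$ is non-zero.
\end{theorem}

\begin{proof}
Let $N\geqslant2$. We claim that $\Xi$ vanishes at $(X_0,X_1,X_2)=(Z_N,Z_{N-1},Z_{N-2})$. Conditions~\ref{c1} and~\ref{c3} follow from (\ref{stored}) and Step~1. So does Condition~\ref{c2} when $f(Z_{N-2})\neq0$. If $f(Z_{N-2})=0$, then $f(Z_{N-1})=0$ by the Main Lemma, and both sides of Condition~\ref{c2} are zero. This proves the claim. By (\ref{lastrel}), all the relations (R2)--(R4) hold at $X_\ell=Z_{N-\ell}$ when $N\geqslant3$.

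Consider the polynomials in $\Z\langle X_\ell\mid\ell\in\Z\rangle$ that vanish at $X_\ell=Z_{N-\ell}$ for all sufficiently large $N$. They form a proper ideal, invariant under $\sigma^{\pm1}$. Let $\mathcal A\neq0$ be the quotient ring. In the skew Laurent series ring $\mathcal A((t;\sigma))$ we have $t^\ell X_0t^{-\ell}=X_\ell$, and $t-1$ is invertible. So all the relations of $R$ hold in this non-zero ring.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We saw in Subsection~\ref{quotients} that $R=\Z\Fr/\Ideal$ with $\Ideal$ finitely generated. The ideal is proper by Theorem~\ref{nonzero}. By Condition~\ref{c1}, the map $\delta\mapsto G_{[\delta]}$ embeds $\Delta$ in $R$.

By Theorem~\ref{simple} and Proposition~\ref{monomials}, each simple quotient is a skew field $D=\Lambda(t;\sigma)$ whose non-zero elements are monomials. It is infinite, since the powers of $t$ are distinct. Suppose that $D$ were finite dimensional over its center. By the Artin--Tate lemma the center would be a finitely generated ring, hence a finite field. Then $D$ would be finite, a contradiction.
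\end{proof}

\subsection{Examples, algorithmic properties}\label{examples}

Taking $\Delta=\Z_2$ gives the setting of \cite{AKPR}. There are finitely many elements of $\Z_2\Fr$ that generate a proper ideal, such that the quotient by any maximal ideal containing them is a skew field of the kind sought there. Taking $\Delta=\mathbb Q$ gives a finitely presented ring all of whose simple quotients are skew fields of characteristic zero with $5$-generated multiplicative groups.

The computability assumption in Theorem~\ref{main} cannot be dropped.

\begin{corollary}
Let $\Delta$ be finitely generated as a skew field. The following statements are equivalent:
\begin{itemize}
\item $\Delta$ has solvable word problem;
\item $\Delta$ embeds in a finitely presented ring all of whose simple quotients are skew fields with finitely generated multiplicative groups.
\end{itemize}
\end{corollary}

\begin{proof}
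A solution of the word problem makes $\Delta$ computable, so Theorem~\ref{main} applies. Conversely, let $\Delta$ lie in a finitely presented ring. Given a polynomial that represents an element of $\Delta$, search simultaneously for a derivation that it is zero and for an inverse. Exactly one search succeeds. This lets us evaluate any rational expression in the generators of $\Delta$ and decide whether it is zero.
\end{proof}

\begin{remark}
It remains open whether an infinite skew field can be finitely presented as a ring. By the argument just given, such a skew field has solvable word problem. In our tower, a polynomial that vanishes at one level vanishes at all later levels, but we have no computable bound for the first level at which it vanishes. The Absorption Relations make such a bound unnecessary. The price is that a maximal ideal of $R$ still has to be chosen.
\end{remark}

\end{document}
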